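\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{IntroTheorem}{Theorem}
\renewcommand{\theIntroTheorem}{\Alph{IntroTheorem}}
\newtheorem{IntroCorollary}[IntroTheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Prim}{Prim}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\Z}{\mathcal Z}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title[The Cuntz semigroup in nuclear dimension at most two]{The Cuntz semigroup of a C*-algebra of nuclear dimension at most two}
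\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every separable C*-algebra $A$ of nuclear dimension at most two, the map $\Cu(A)\to\Cu(A\otimes\Z)$ is an order-embedding, and that this fails in dimension three. Cuntz comparison in $A$ is decided by the $K$-theory of a quotient and the traces of an ideal, and the Murray--von Neumann semigroup of $A$ is computed explicitly. We also prove a sharp stable range theorem in all dimensions: if $A$ has nuclear dimension $n$ and no irreducible representation of dimension less than $k$, then $\pi_j(U(A))\cong K_{j+1}(A)$ for $j<2k-n$.

\medskip\noindent\textbf{Keywords.} Cuntz semigroup, nuclear dimension, non-stable $K$-theory
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper determines the order on the Cuntz semigroup of an arbitrary separable C*-algebra of nuclear dimension at most two. The Cuntz semigroup $\Cu(A)$ records the comparison theory of Hilbert $A$-modules \cite{CEI08}. It contains unstable information about vector bundles, so one can only hope to control it by $K$-theory and traces under an assumption on dimension. Robert and Tikuisis did this for commutative C*-algebras of dimension at most three \cite{RT11}. Recently, Chan \cite{Cha26} computed the Cuntz semigroup of the C*-algebra of a finite graph, extending the computation of its Murray--von Neumann semigroup by Ara, Moreno and Pardo \cite{AMP07}. Among the consequences in \cite{Cha26} is that these Cuntz semigroups are almost unperforated.

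Graph C*-algebras serve as test cases for the non-simple theory because they combine stably finite, purely infinite and type I behaviour. The argument of \cite{Cha26} is an induction over a finite lattice of gauge-invariant ideals, and it uses the Cuntz--Krieger relations. On the other hand, Evington, Faurot and Schafhauser have shown that all graph C*-algebras have nuclear dimension at most two \cite{EFS26}. One is led to ask: \emph{does low nuclear dimension, by itself, remove all unstable phenomena from the Cuntz semigroup?}

For separable algebras without elementary subquotients, finite nuclear dimension implies absorption of the Jiang--Su algebra $\Z$ by a recent theorem of OpenAI \cite{OAI26}, which proves a conjecture from \cite{RT17}. The absence of unstable phenomena then goes back to R{\o}rdam \cite{Ror04} and Jiang \cite{Jia97}. The difficulty is in the remaining algebras. Their elementary subquotients can lie densely in the spectrum, so there need not be a composition series separating a type I part from a $\Z$-stable part.

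\subsection*{Description of the main theorem}

An example shows what has to be excluded. Let $\mathcal T_m$ be the Toeplitz algebra of the unit sphere in $\mathbb C^m$, an extension of $C(S^{2m-1})$ by the compact operators, and let $e\in\mathcal T_m$ be a projection of rank one. The class of $e$ in $K_0(\mathcal T_m)$ is zero. In the graph C*-algebra $\mathcal T_1$, the unilateral shift gives $1\oplus e\sim 1$. In $\mathcal T_2$, which has nuclear dimension three, $1\oplus e$ is not even subequivalent to $1$; see Example~\ref{ex:sharp}. Neither $K$-theory nor traces detect this failure, and it disappears after tensoring with $\Z$. Our main theorem says that nothing of this kind happens below dimension three.

\begin{IntroTheorem}\label{thm:A}
Let $A$ be a separable C*-algebra of nuclear dimension at most two. Then the map $\Cu(A)\to\Cu(A\otimes\Z)$ induced by $a\mapsto a\otimes1$ is an order-embedding. This fails for $\mathcal T_2$, which has nuclear dimension three.
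\end{IntroTheorem}

There is no hypothesis on the ideal lattice, the stable rank, the traces or the UCT. The proof gives an intrinsic criterion for comparison (Proposition~\ref{prop:criterion}). A comparison splits the spectrum into a closed part, where it is an equivalence of projections governed by $K$-theory, and an open part, where it is governed by a tracial index. The embedding need not be surjective, as $A=\mathbb C$ shows. We identify its image on classes of projections, but we do not describe the rest of the image.

For a C*-algebra $I$, let $K_0(I)^{++}$ be the set of classes in $K_0(I)$ which pair strictly positively with every non-zero, densely defined, lower semicontinuous trace on $I$. If there is no such trace, this is all of $K_0(I)$.

\begin{IntroTheorem}\label{thm:B}
Let $A$ be a separable C*-algebra of nuclear dimension at most two. Sending a projection to its class in $K_0$ of the ideal it generates is an isomorphism
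\[
V(A)\;\cong\;\bigsqcup_{I}K_0(I)^{++},
\]
where $I$ runs over the ideals of $A$ with compact primitive ideal space, and classes in $K_0(I)$ and $K_0(J)$ are added in $K_0(I+J)$. In particular, $V(A)\cong V(A\otimes\Z)$.
\end{IntroTheorem}

Both theorems rest on a cancellation theorem for Hilbert modules which is valid in every dimension. It also shows that nuclear dimension controls the topology of unitary groups exactly as covering dimension does for matrix-valued functions. Write $U(A)$ for the group of unitaries in $1+A$.

\begin{IntroTheorem}\label{thm:C}
Let $A$ be a separable C*-algebra of nuclear dimension $n<\infty$ with no irreducible representation of dimension less than $k$, where $k\geq1$. For $j\geq0$, the map $\pi_j(U(A))\to K_{j+1}(A)$ is bijective if $j<2k-n$ and surjective if $j=2k-n$.
\end{IntroTheorem}

For $k\geq2$ and $1\leq n\leq 2k$, neither bound can be improved. Indeed, $\pi_j(U(M_k(C(S^n))))$ has $\pi_{j+n}(U(k))$ as a summand, $\pi_{2k}(U(k))$ is finite and non-zero, and $\pi_{2k+1}(U(k))$ is finite.

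We prove all three theorems in a stronger form. The nuclear dimension need only be finite, and the numerical bound is needed only for the subquotients which are Morita equivalent to commutative algebras.

\subsection*{Consequences}

The first two statements below concern all graph C*-algebras of countable graphs, by \cite{EFS26}. The first extends the almost unperforation theorem of \cite{Cha26}. The second is a counterpart, with no assumption on stable rank, of the weak cancellation theorems in \cite{RW10} and \cite{Cha26}.

\begin{IntroCorollary}\label{cor:D}
Let $A$ be a separable C*-algebra of nuclear dimension $n<\infty$.
\begin{enumerate}
\item If $n\leq2$, then $\Cu(A)$ is almost unperforated.
\item If $n\leq2$ and $x,y,z\in\Cu(A)$ satisfy $x+z\ll y+z$, $z\leq\infty x$ and $z\leq\infty y$, then $x\leq y$.
\item If $n\leq1$, then $\pi_0(U(A))\to K_1(A)$ is bijective.
\item If $A$ has no finite-dimensional irreducible representation, then $\pi_j(U(A))\cong K_{j+1}(A)$ for all $j\geq0$. In particular, if $A$ is unital and properly infinite, then it is $K_1$-injective.
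\end{enumerate}
\end{IntroCorollary}

Without the assumption on dimension, $K_1$-injectivity can fail for simple algebras \cite{Tom26} and for properly infinite ones \cite{PI26}. Conclusions like (4) were known for $\Z$-stable algebras \cite{Jia97}, and under assumptions of divisibility together with stable rank or strict comparison \cite{Rie87,EHSSTW26}.

\subsection*{Structure of the paper}

Section~\ref{sec:prelim} fixes notation and lists the results we quote. In Section~\ref{sec:comparison}, we show that a large enough tracial gap implies Cuntz comparison. Section~\ref{sec:cancellation} proves the cancellation theorem and Theorem~\ref{thm:C}. In Section~\ref{sec:defect}, we perturb semi-Fredholm operators of positive defect to injective ones. Section~\ref{sec:main} contains the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}, and Section~\ref{sec:consequences} derives Corollary~\ref{cor:D}.

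\section{Preliminaries}\label{sec:prelim}

All C*-algebras to which we apply our results are separable, and all Hilbert modules are countably generated. We refer to \cite{Lan95} for Hilbert modules and to \cite{APT18,CEI08} for Cuntz semigroups.

\subsection{Hilbert modules}

We write $\LL(E,F)$ and $\K(E,F)$ for the adjointable and the compact operators. If $I$ is an ideal, we regard $\K(EI,FI)$ as a subspace of $\K(E,F)$ and call its elements \textbf{compact over $I$}. The natural maps
\begin{equation}\label{eq:glue}
\begin{aligned}
\LL(E)/\K(EI)&\to\LL(E)/\K(E)\oplus\LL(E/EI),\\
\LL(E)&\to\LL(E)/\K(EI)\oplus\LL(EI)
\end{aligned}
\end{equation}
are injective, so invertibility can be tested in their targets.

For an irreducible representation $\pi$ of $A$, let $E_\pi=E\otimes_\pi H_\pi$ and $\rk_\pi E=\dim E_\pi$. The rank is lower semicontinuous, so the representations with $\rk_\pi E\geq K$ form the spectrum of an ideal. If $E$ is full and $\rk_\pi E<\infty$, then $\pi(A)=\K(H_\pi)$.

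An operator $T\in\LL(E,F)$ is left invertible if $T^*T$ is invertible, and we then put $\cok T=(TE)^\perp$. Along a norm-continuous path $T_\tau$ of left invertible operators, the cokernels are isomorphic. Suppose in addition that $T_0$ and $T_1$ are isometries and that each $T_\tau-T_0$ is compact over $I$. Then
\begin{equation}\label{eq:path}
T_1=uT_0\quad\text{for some $u$ in the identity component of }U(\K(FI)).
\end{equation}
To see this, pass to polar parts and subdivide the path. For two nearby isometries $V$ and $V'$, take $u$ to be the sum of $V'V^*$ and the polar part of $(1-V'V'^*)(1-VV^*)$.

\subsection{The Cuntz semigroup}

We view elements of $\Cu(A)$ as classes of Hilbert modules. Write $X\Subset Y$ if $X$ is a closed submodule of $Y$ on which some positive contraction in $\K(Y)$ acts as the identity. In this case $[X]\ll[Y]$, and $X\Subset X^+\Subset Y$ for some $X^+$. Moreover, $[Y]$ is the supremum of such classes $[X]$. We call a module \textbf{compactly supported} over an ideal $I$ if it is compactly contained, in this sense, in some Hilbert $I$-module.

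A \textbf{functional} is an additive map $\lambda:\Cu(A)\to[0,\infty]$ which preserves zero, order and increasing suprema. Each $\rk_\pi$ is a functional. For nuclear $A$, the functionals are the dimension functions $d_\tau$ of lower semicontinuous traces \cite[Section 4]{ERS11}. Let $\wh x$ denote the function $\lambda\mapsto\lambda(x)$. We use the following facts.

\begin{enumerate}[label=(C\arabic*)]
\item If $[X]\leq[Y]$, $b\in\K(X)_+$ and $\epsilon>0$, then $(b-\epsilon)_+=w^*w$ for some $w\in\K(X,Y)$. In particular, every $X'\Subset X$ embeds isometrically in $Y$ \cite{CEI08}.
\item If $x+f\leq y$, $x'\ll x$ and $f'\ll f$, then there is $w\geq f'$ with $x'+w\leq y\leq x+w$. This is axiom (O5) of \cite{APT18}.
\item If $2\wh x\leq\wh y$ and $x'\ll x$, then $(m+1)x'\leq my$ for some $m$ \cite[Section 2.2]{Rob13}.
\end{enumerate}

\subsection{Nuclear dimension}

We use the permanence properties of nuclear dimension from \cite[Section 2]{WZ10}, the structure theorem for order zero maps \cite{WZ09}, and the fact that c.p.c.\ order zero maps out of a matrix algebra lift along surjections. Let $A$ have nuclear dimension at most $n$.

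\begin{enumerate}[label=(C\arabic*),start=4]
\item If $2\wh x\leq\wh y_i$ for $i=0,\dots,n$, then $x\leq y_0+\dots+y_n$. This is Robert's $n$-comparison theorem \cite{Rob11}, combined with (C3).
\item Suppose that $A$ has no irreducible representation of dimension less than $k$. Let $y$ be the class of a strictly positive element, and let $y'\ll y$. There are c.p.c.\ order zero maps $\sigma_1,\dots,\sigma_{2(n+1)}:M_k\to A$ with $y'\leq[\sum_j\sigma_j(1)]$. There is also $a\in A_+$ with $y'\leq k[a]\leq2(n+1)y$ \cite[Proposition 3.2]{RT17}.
\end{enumerate}

\begin{definition}
The \textbf{elementary dimension} $\edim A$ is the supremum of $\dim Y$ over all locally compact spaces $Y$ such that $C_0(Y)$ is Morita equivalent to an ideal of a quotient of $A$. It is zero if there is no non-empty such $Y$.
\end{definition}

The elementary dimension is Morita invariant, does not increase on passing to ideals or quotients, and is at most the nuclear dimension. The algebra $A\otimes\Z$ has elementary dimension zero, and it has finite nuclear dimension whenever $A$ does.

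\begin{lemma}\label{lem:product}
If $X$ is a second countable, locally compact Hausdorff space, then $\edim(C_0(X)\otimes A)\leq\dim X+\edim A$.
\end{lemma}

\begin{proof}
We may assume that $A$ is stable. By \cite{Bro77}, it suffices to bound $\dim Y$ when $C_0(Y)$ is a hereditary subalgebra of a quotient of $C_0(X,A)$. View $Y$ as a subspace of $X\times\Prim A$, and fix $(x_0,\pi_0)\in Y$. Choose $b\in C_0(X,A)_+$ whose image lies in $C_0(Y)$ and is non-zero at this point. Then $\pi(b(x))$ has rank at most one for all $(x,\pi)\in Y$.

Take $0<\epsilon<\|\pi_0(b(x_0))\|$ and an open neighbourhood $O$ of $x_0$ on which $\|b(x)-b(x_0)\|<\epsilon$. Put $a=(b(x_0)-\epsilon)_+$. Then $\pi(a)$ has rank at most one whenever $(x,\pi)\in Y$ and $x\in O$. Modulo the common kernel of these representations, $a$ generates a commutative hereditary subalgebra $C_0(Y_0)$, and $\dim Y_0\leq\edim A$. The neighbourhood $\{(x,\pi)\in Y: x\in O,\ \pi(a)\neq0\}$ of $(x_0,\pi_0)$ is a subspace of $X\times Y_0$. The claim follows, since the dimension of a separable metrisable space is determined locally.
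\end{proof}

\section{Comparison up to a constant}\label{sec:comparison}

Robert and Tikuisis proved Theorem~\ref{thm:comparison} below for algebras without simple purely infinite subquotients \cite[Theorem 3.7]{RT17}. We need it in general. We follow their construction of orthogonal elements, adding an argument for the quotient which has no traces. The idea of producing a self-adjoint element with full positive and negative parts from commuting copies of an algebra is due to \cite{OAI26}, where Gaussian tensors are used. In our situation two copies suffice, and the element can be written down.

\subsection{Elements with both signs}

In this subsection, $D$ has nuclear dimension at most $n$, compact primitive ideal space and no non-zero elementary quotient. By compactness, every proper ideal of $D$ lies in a maximal ideal $P$. For $a$ in the unitisation $D^+$, let $\|a\|_P$ be the norm of $a$ as a multiplier of $D/P$. Put $L=4(n+1)^2$.

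\begin{lemma}\label{lem:central}
Let $\mathcal F\subseteq D^+$ be a finite set of contractions, let $k\geq1$ and $\epsilon>0$. Let $\mathcal F_0\subseteq\mathcal F$ and $c>0$ satisfy $\max_{a\in\mathcal F_0}\|a\|_P\geq c$ for every maximal ideal $P$. Then there are c.p.c.\ order zero maps $\theta_1,\dots,\theta_L:M_k\to D$ such that $\|[\theta_l(x),a]\|\leq\epsilon\|x\|$ for $a\in\mathcal F$, and
\[
\max_{l}\max_{a\in\mathcal F_0}\|\theta_l(1)a\|_P\geq\frac{c}{2(n+1)}\quad\text{for every maximal ideal }P.
\]
\end{lemma}

\begin{proof}
Let $\eta>0$ be small and let $N>1/\eta$ be an integer. Choose finite-dimensional algebras $F_0,\dots,F_n$, c.p.c.\ maps $\psi_i:D^+\to F_i$ and c.p.c.\ order zero maps $\phi_i:F_i\to D^+$ such that, for $a\in\mathcal F$ and $e_i=\phi_i\psi_i(1)$,
\[
\Big\|a-\sum_i\phi_i\psi_i(a)\Big\|<\eta,\qquad\|\phi_i\psi_i(a)-ae_i\|<\eta,\qquad\|\phi_i\psi_i(a)-e_ia\|<\eta.
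\]
The last two conditions hold for all sufficiently good approximations. Indeed, in the sequence algebra the limits of the $\phi_i\psi_i$ are completely positive maps summing to a unital *-homomorphism. By Arveson's Radon--Nikodym theorem \cite{Arv69}, each is the product of that homomorphism with a commuting element.

Let $b$ index the matrix summands $M_{r(b)}$ of $F_0,\dots,F_n$. For $b$ of colour $i$, put $h_b=\phi_i(e^b_{11})$ and write $\psi_b$ for the corresponding component of $\psi_i$. For $1\leq s\leq N$, let $g_s$ be a continuous non-negative function which is non-zero exactly on the open interval of radius $1/N$ about $s/N$. Put $B_{b,s}=\ol{g_s(h_b)Dg_s(h_b)}$. The supporting *-homomorphism of $\phi_i$ identifies $M_{r(b)}\otimes B_{b,s}$ with a subalgebra of $D$. For a fixed colour $i$ and a fixed parity of $s$, these subalgebras are orthogonal. On their direct sum, multiplication by $\phi_i(y)$ on either side differs by at most $\eta\|y\|$ from multiplication by $\bigoplus(s/N)y_b\otimes1$.

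Call $(b,s)$ \emph{heavy} if $(s/N)\|\psi_b(a)\|\geq3c/(4(n+1))$ for some $a\in\mathcal F_0$. Let $P$ be maximal. Some $a\in\mathcal F_0$ and some $b$ satisfy $\|h_b\|_P\|\psi_b(a)\|\geq(c-\eta)/(n+1)$. Taking $s/N$ nearest to $\|h_b\|_P$ gives, for small $\eta$, a heavy pair with $B_{b,s}\not\subseteq P$. The image of $B_{b,s}$ in $D/P$ is simple and non-elementary. Hence the common kernel $B^0_{b,s}$ of the irreducible representations of $B_{b,s}$ of dimension less than $k$ is not contained in $P$ either.

Thus the algebras $B^0_{b,s}$ of the heavy pairs generate $D$ as an ideal. By (C5) and compactness of $\Prim D$, there are c.p.c.\ order zero maps $\sigma_{b,s,j}:M_k\to B^0_{b,s}$, for $1\leq j\leq2(n+1)$, whose images generate $D$ as an ideal. By compactness again, after applying a function which equals one outside a small neighbourhood of zero, each $P$ satisfies $\|\sigma_{b,s,j}(1)\|_P=1$ for some heavy $(b,s)$ and some $j$.

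For each colour, parity and $j$, define
\[
\theta(x)=\sum(s/N)\,\psi_b(1)\otimes\sigma_{b,s,j}(x),
\]
summing over the heavy pairs of that colour and parity. These are $L$ c.p.c.\ order zero maps. For $a\in\mathcal F$ and $\|x\|\leq1$, both $a\theta(x)$ and $\theta(x)a$ are within $3\eta$ of $\sum(s/N)\psi_b(a)\otimes\sigma_{b,s,j}(x)$. Both conclusions follow for small $\eta$.
\end{proof}

\begin{lemma}\label{lem:signs}
Let $a\in D^+$ be self-adjoint and let $\eta>0$. There is a self-adjoint $h\in D$ with $\|h\|\leq\eta$ such that $h_+$ and $h_-$ are full and $a+h$ is not a scalar on any simple quotient of $D$.
\end{lemma}

\begin{proof}
Put $c=1/(4(n+1)^2)$, and list the pairs in $\{1,\dots,L\}^2$ as $(l_t,l'_t)$ for $1\leq t\leq L^2$. Choose $\mu_t>0$ with $\sum_t\mu_t<\eta$, and then even integers $k_t$, such that
\[
\sum_{s<t}\mu_s\leq\frac{c\mu_t}4\qquad\text{and}\qquad\sum_{s>t}\mu_s\frac{k_t}{k_s}\leq\frac{c\mu_t}4 .
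\]
Let $k=\max_tk_t$. Let $q_t^\pm\in M_k\otimes M_k$ be the projection onto the unit vector $k_t^{-1/2}\sum_{p\leq k_t}(\pm1)^pe_p\otimes e_p$. These two projections are orthogonal.

For each $m$, apply Lemma~\ref{lem:central} twice with tolerance $1/m$. The first application, with $\mathcal F_0=\{1\}$, gives maps $\theta_l$ almost commuting with $a$. The second, with $\mathcal F_0=\{\theta_l(1)\}_l$, gives maps $\theta'_l$ almost commuting with $a$ and with the matrix units of all the $\theta_l$. For every $P$, some $t$ has $\|\theta'_{l'_t}(1)\theta_{l_t}(1)\|_P\geq c$. Let $h_m$ be the real part of
\[
\sum_t\mu_t\,(\theta_{l_t}\times\theta'_{l'_t})(q_t^+-q_t^-),\qquad\text{where }(\theta\times\theta')(x\otimes y)=\theta(x)\theta'(y).
\]
For large $m$ we have $\|h_m\|\leq\eta$.

Suppose that for infinitely many $m$ there is a maximal ideal $P_m$ modulo which $h_m\geq0$, or $h_m\leq0$, or $a+h_m$ is scalar. Pass to an ultraproduct of the multiplier algebras of the $D/P_m$. There, the families $\theta$ and $\theta'$ commute with each other and with $a$, and the limit $h$ has one of the same three properties. For some $t$, the unital C*-algebra generated by $\theta,\theta',a$ has an irreducible representation $\rho$ with $\|\rho(\theta_{l_t}(1)\theta'_{l'_t}(1))\|\geq c$. As $\rho(a)$ is scalar, we obtain a contradiction once we show that $\rho(h)$ has both positive and negative spectrum.

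The two families generate commuting factors in $\rho$. Hence the C*-algebra they generate surjects onto their spatial tensor product, and we may compute there. Write $\alpha=\rho\theta_{l_t}$ and $\alpha'=\rho\theta'_{l'_t}$, with supporting *-homomorphisms $\pi$ and $\pi'$. Choose unit vectors $\xi$ and $\xi'$ in the ranges of $\pi(e_{11})$ and $\pi'(e_{11})$ which almost attain the norms of $\alpha(e_{11})$ and $\alpha'(e_{11})$. Put
\[
\zeta^\pm=k_t^{-1/2}\sum_{p\leq k_t}(\pm1)^p\,\pi(e_{p1})\xi\otimes\pi'(e_{p1})\xi'.
\]
In the state given by $\zeta^\pm$, the $t$-th term of $h$ has sign $\pm$ and modulus arbitrarily close to $\mu_t\|\alpha\|\|\alpha'\|\geq c\mu_t$. A term with $s<t$ has modulus at most $\mu_s$.

Let $s>t$, and let $Q$ be the image of $q_s^+$ or $q_s^-$. A product state takes value at most $1/k_s$ on $Q$, because its two factors induce positive matrices of trace at most one. As $\zeta^\pm$ is a combination of $k_t$ product unit vectors with coefficients of modulus $k_t^{-1/2}$, we get $\langle Q\zeta^\pm,\zeta^\pm\rangle\leq k_t/k_s$. So the $s$-th term has modulus at most $\mu_sk_t/k_s$. The terms with $s\neq t$ total at most $c\mu_t/2$, and both signs occur.
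\end{proof}

\subsection{The comparison theorem}

\begin{lemma}\label{lem:split}
Let $B$ have nuclear dimension at most $n$ and no irreducible representation of dimension less than $k=2n+3$. Let $y$ be the class of a strictly positive element, and let $y'\ll y$. There are $f,w\in\Cu(B)$ with
\[
f+w\leq y,\qquad y'\leq2kf\qquad\text{and}\qquad\wh y\leq k\wh w.
\]
\end{lemma}

\begin{proof}
By (C5), there are $a\in B_+$ and $\delta>0$ with $y'\leq k[(a-4\delta)_+]$ and $k[a]\leq(k-1)y$. Let $D$ be the quotient of $B$ by the ideal generated by $(\delta-a)_+B$. The image of $a$ is invertible in the multiplier algebra of $D$. So $D$ is unital (possibly zero), and $k[1]\leq(k-1)[1]$ in $\Cu(D)$. Every non-zero functional on $\Cu(D)$ is therefore infinite on all full classes, and $D$ has no non-zero elementary quotient.

Lemma~\ref{lem:signs} and lifting give a self-adjoint $a'\in B$ with $\|a'-a\|\leq\delta/2$ which is not scalar on any simple quotient of $D$. Put
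\[
B_0=\ol{(2\delta-a')_+B(2\delta-a')_+}\qquad\text{and}\qquad B_1=\ol{(a'-2\delta)_+B(a'-2\delta)_+}.
\]
Let $D'$ be the quotient of $B$ by the ideal generated by $B_0$. In $D'$ we have $a'\geq2\delta$, so $D'$ is a quotient of $D$. Since $a'\neq2\delta$ in each simple quotient, the image of $B_1$ is full in $D'$. Repeated use of Lemma~\ref{lem:signs} gives $n+1$ orthogonal full positive elements in this image. By (C4), the image contains two orthogonal projections equivalent to $1_{D'}$. Lift the resulting copy of $M_2$ to a c.p.c.\ order zero map $\phi:M_2\to B_1$, and put $b_i=\phi(e_{ii})$.

Write $[B_i]$ for the class of a strictly positive element of $B_i$. Let
\[
w=[B_0]+[(b_1-\tfrac12)_+]\qquad\text{and}\qquad f=\big[\,\ol{(\tfrac12-b_1)_+B_1(\tfrac12-b_1)_+}\,\big].
\]
The three pieces are orthogonal, so $f+w\leq y$. The algebra defining $f$ contains $b_2$. Hence $[(a-4\delta)_+]\leq[B_1]\leq f+[b_1]\leq2f$, which gives $y'\leq2kf$.

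The class $w$ is full in $B$, and
\[
y\leq[B_0]+[(a'-\delta)_+]\leq w+[(a-\delta/2)_+].
\]
If $\lambda(w)<\infty$, then fullness of $w$ shows that the last class has finite value, so $\lambda(y)<\infty$. Now $\lambda(y)\leq\lambda(w)+\frac{k-1}k\lambda(y)$ gives $\lambda(y)\leq k\lambda(w)$.
\end{proof}

\begin{theorem}\label{thm:comparison}
Let $A$ have nuclear dimension at most $n$, and put $M=M(n)=8(2n+3)^{n+1}$. If $x,y\in\Cu(A)$ and $M\wh x\leq\wh y$, then $x\leq y$.
\end{theorem}

\begin{proof}
Let $I$ be the ideal generated by $x$. The map $[E]\mapsto[EI]$ is additive and preserves order and suprema, so we may assume that $A=I$. Put $k=2n+3$ and fix $x'\ll x$.

Suppose that $8k\wh x\leq\wh{y_i}$ for some class $y_i=[Y]$. Then $Y$ has rank at least $8k$ in every irreducible representation. By (C3), there is $y_i'\ll y_i$ with $4k\wh{x'}\leq\wh{y_i'}$. Lemma~\ref{lem:split}, applied to $\K(Y)$, gives $f_i+y_{i+1}\leq y_i$ with $2\wh{x'}\leq\wh{f_i}$ and $\wh{y_i}\leq k\,\wh{y_{i+1}}$. Starting from $y_0=y$, the choice of $M$ allows this step for $i=0,\dots,n$. By (C4), $x'\leq f_0+\dots+f_n\leq y$.
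\end{proof}

The multiplicative gap can be replaced by an additive one.

\begin{corollary}\label{cor:gap}
With $A$ and $M$ as above, suppose that $x\leq\infty f$ and $\wh x+2M\wh f\leq\wh y$. Then $x\leq y$.
\end{corollary}

\begin{proof}
Let $x'\ll x$. There are $f'\ll f$ and positive elements $a_1,\dots,a_N$ with $[a_i]\leq f'$ and $x'\leq[a_1+\dots+a_N]\leq x$. Put $x_j=[a_1+\dots+a_j]$, so that $x_0=0$ and $x_{j+1}\leq x_j+f'$. We show by induction that $x_j+f\leq y$. The case $j=0$ is Theorem~\ref{thm:comparison}.

Given $x_j+f\leq y$ and $u\ll x_j$, (C2) provides $w\geq f'$ with $u+w\leq y\leq x_j+w$. If $\lambda(w)<\infty$, then $\lambda(x_j)\leq N\lambda(f')<\infty$. We can therefore cancel $\lambda(x_j)$ in
\[
\lambda(x_j)+2M\lambda(f)\leq\lambda(y)\leq\lambda(x_j)+\lambda(w).
\]
Thus $2M\wh f\leq\wh w$, and $2f\leq w$ by Theorem~\ref{thm:comparison}. Taking the supremum over $u$ gives $x_j+2f\leq y$, and hence $x_{j+1}+f\leq y$.
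\end{proof}

\section{Cancellation of Hilbert modules}\label{sec:cancellation}

The proofs in this section and the next divide the spectrum into two parts. Where the relevant rank is small, the algebra is of type I and we use obstruction theory. Where it is large, we use Section~\ref{sec:comparison}.

\subsection{Small rank}

Let $\beta\in\LL(E)_+$. We call $t\in\LL(E,F)$ \textbf{$\beta$-injective} if $t^*t+\beta$ is invertible. Suppose that $t^*t+\beta$ is invertible modulo $\K(E)$ and that $\pi(A)=\K(H_\pi)$. Then the restriction of $t_\pi$ to $\ker\beta_\pi$ is a left semi-Fredholm operator into $F_\pi$. Let $\gamma_\pi(t)\in\mathbb Z\cup\{\infty\}$ be the dimension of its cokernel minus the dimension of its kernel.

\begin{lemma}\label{lem:low}
Suppose that $\edim A\leq d$ and that $\pi(A)=\K(H_\pi)$ for every irreducible representation $\pi$. Let $t^*t+\beta$ be invertible modulo $\K(E)$, and suppose that $2\gamma_\pi(t)\geq d-1$ for all $\pi$. Then $t$ has a $\beta$-injective compact perturbation.
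\end{lemma}

\begin{proof}
Call an ideal $J$ \emph{good} if some compact perturbation of $t$ is $\beta$-injective modulo $\K(EJ)$. By \eqref{eq:glue}, this means that the conclusion holds over $A/J$. The ideal $A$ is good. If the closure of the union of a chain of ideals is good, then so is a member of the chain. If the lemma fails, we may therefore pass to the quotient by a maximal ideal among those which are not good. So we may assume that every non-zero ideal is good.

As $A$ is of type I, it has a non-zero ideal $J$ which is Morita equivalent to some $C_0(Y)$, and $\dim Y\leq d$. Perturb $t$ so that it is $\beta$-injective modulo $\K(EJ)$. By \eqref{eq:glue}, it suffices to solve the problem over $J$. Thus we may assume that $A=C_0(Y)$.

Embed $E$ and $F$ as complemented submodules of $C_0(Y,\ell^2)$, with projections $P_E$ and $P_F$. Let $\Omega$ be the set of $(y,k)\in Y\times\K(\ell^2)$ such that $(t+P_FkP_E)_y$ is $\beta_y$-injective. Choose an invertible positive $z$ which is a compact perturbation of $t^*t+\beta$. After conjugation by $z^{-1/2}$, the operator whose invertibility defines $\Omega$ is the identity plus a compact operator depending norm-continuously on $(y,k)$. Hence $\Omega$ is open, and it contains $(y,0)$ for $y$ outside a compact set.

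The fibre $\Omega_y$ consists of those $k$ for which the perturbed operator is injective on $N=\ker\beta_y$. We claim that it is $2\gamma$-connected, where $\gamma=\gamma_y(t)\geq0$. Only the part of $k$ from $N$ to $F_y$ matters. A compact family in $\Omega_y$ can be deformed so that these parts vanish on $N\ominus N_0$, where $N_0$ is finite-dimensional and $t_y$ is bounded below on $N\ominus N_0$. For such $k$, the condition is injectivity of the induced map
\[
N_0\to F_y\ominus t_y(N\ominus N_0).
\]
The target has dimension $\dim N_0+\gamma$. So these $k$ form a space homotopy equivalent to a complex Stiefel manifold of frames of codimension $\gamma$, which is $2\gamma$-connected. This proves the claim.

We now apply Michael's selection theorem \cite[Theorem 1.2]{Mic56}. It concerns a lower semicontinuous map from a paracompact space of dimension at most $d$ to an equi-$LC^{d-1}$ family of non-empty, closed, $(d-1)$-connected subsets of a complete metric space. It says that every continuous selection over a closed subset extends to the whole space. The map $y\mapsto\{y\}\times\Omega_y$ into the completely metrisable space $\Omega$ satisfies these hypotheses, the local ones because $\Omega$ is open and balls are convex. Extending the zero section from the complement of a large relatively compact open set gives the required perturbation.
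\end{proof}

\subsection{Large rank}

The next lemma replaces the general position arguments of \cite{Rie87}. It finds the extra room needed for a homotopy by applying comparison over an interval.

\begin{lemma}\label{lem:interval}
Let $A$ have nuclear dimension at most $n$, and put $K=2M(2n+1)$. Let $s_0,s_1\in\LL(G,H)$ be isometries with compact difference, and suppose that $K[G]\leq[\cok s_i]$ for $i=0,1$. Then $s_1=us_0$ for some $u$ in the identity component of $U(\K(H))$.
\end{lemma}

\begin{proof}
Choose positive contractions $e,\rho\in\K(G)$ with $\rho e=e$ such that $s'=s_0+(s_1-s_0)e$ is within $1/2$ of $s_1$. The segment from $s'$ to $s_1$ consists of left invertible operators, and $s'(1-\rho)=s_0(1-\rho)$.

Let $a:[0,1]\to[0,1]$ be continuous, zero at the endpoints and one on $[\frac13,\frac23]$. Define a norm-continuous path by
\[
R(\tau)=s_0(1-a(\tau)\rho)\ \text{ for }\tau\leq\tfrac12,\qquad R(\tau)=s'(1-a(\tau)\rho)\ \text{ for }\tau\geq\tfrac12 .
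\]
Let $Y$ be the Hilbert $C([0,1],A)$-module of all $\xi\in C([0,1],H)$ with $R(\tau)^*\xi(\tau)=0$ for every $\tau$. It contains both $C_0([0,\frac23),\cok s_0)$ and $C_0((\frac13,1],\cok s')$. Therefore $K[C([0,1],G)]\leq2[Y]$.

The algebra $C([0,1],A)$ has nuclear dimension at most $2n+1$, so Theorem~\ref{thm:comparison} gives $[C([0,1],G)]\leq[Y]$. By (C1), there is a continuous path $w(\tau)\in\K(G,H)$ with $R(\tau)^*w(\tau)=0$ and $w(\tau)^*w(\tau)=(\rho-\frac14)_+$. The path $T=R+aw$ runs from $s_0$ to $s'$ through compact perturbations of $s_0$, and
\[
T^*T\geq\tfrac14(1-a\rho)^2+a^2(\rho-\tfrac14)_+ .
\]
The right side is invertible. Apply \eqref{eq:path}.
\end{proof}

\begin{theorem}\label{thm:cancel}
Let $A$ have finite nuclear dimension and $\edim A\leq d$. Let $J$ be an ideal, $F$ a Hilbert $A$-module and $G$ a Hilbert $J$-module. Let $s\in\LL(G,F\oplus G)$ be an isometry which differs from the inclusion by a compact operator, and put $E=\cok s$. Suppose that in every irreducible representation $\pi$ of $J$,
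\[
\rk_\pi E\geq1\qquad\text{and}\qquad\rk_\pi F\geq\max\{1,d/2\}.
\]
Put $H=\ell^2(J)$. Then there is $u$ in the identity component of $U(\K(FJ\oplus G\oplus H))$ such that $u(s\oplus1_H)$ is the inclusion of $G\oplus H$. In particular, $u$ restricts to a unitary $v:E\to F$ which differs from the coordinate projection onto $F$ by an operator compact over $J$.
\end{theorem}

\begin{proof}
We may replace $A$ by $J$ and $G$ by $G\oplus H\cong\ell^2(A)$. Let $\iota$ denote the inclusion of $G$. Take $K$ as in Lemma~\ref{lem:interval}, and let $I$ be the ideal on which $F$ has rank at least $K$. If $E$ or $F$ has finite rank at $\pi$, then $\pi(A)=\K(H_\pi)$, and the two ranks agree by invariance of the Fredholm index. So $E$ also has rank at least $K$ on $I$.

\textbf{Step 1: the quotient $A/I$.} Apply Lemma~\ref{lem:low} over $C_0((0,1))\otimes A/I$, with $\beta=0$, to the linear path from $s$ to $\iota$. The elementary dimension is at most $d+1$ by Lemma~\ref{lem:product}, and the index $\gamma$ is the rank of $F$, which is at least $d/2$. We obtain a path of left invertible compact perturbations of $\iota$ which joins $s$ to $\iota$ over $A/I$. The unitary given by \eqref{eq:path} lifts to the identity component over $A$. So we may assume that $s-\iota$ is compact over $I$. It then suffices to work over $I$, and we assume that $A=I$.

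\textbf{Step 2: the ideal $I$.} Let $\pi$ be irreducible. By Kadison's transitivity theorem and lifting, there are c.p.c.\ order zero maps $\phi:M_K\to\K(E)$ and $\psi:M_K\to\K(F)$ which are non-zero at $\pi$. Choose $r\in\psi(e_{11})\K(E,F)\phi(e_{11})$ which is non-zero at $\pi$. The module $G'=\ol{rE}$ is non-zero at $\pi$ and satisfies $K[G']\leq[E]$ and $K[G']\leq[F]$.

Countably many such modules together generate $A$. List them as $G_1,G_2,\dots$, each infinitely often. Then $\bigoplus_iG_i\cong\ell^2(A)$ \cite[Proposition 7.4]{Lan95}, and we identify this sum with $G$. As $s-\iota$ is compact, it is small on $\bigoplus_{i>N}G_i$ for large $N$. By \eqref{eq:path}, we may assume that $s=\iota$ on this tail. Then $s$ maps $G_1\oplus\dots\oplus G_N$ into $F\oplus G_1\oplus\dots\oplus G_N$.

Inside the latter module, the cokernels of $s|_{G_N}$ and $\iota|_{G_N}$ contain copies of $E$ and $F$ respectively. By Lemma~\ref{lem:interval}, we may assume that $s=\iota$ on $G_N$. Descending induction on $N$ completes the proof.
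\end{proof}

We record a way of producing isometries to which Theorem~\ref{thm:cancel} applies. It is a module version of the reduction of weak cancellation to cancellation of projections in \cite{RW10} and \cite[Section 2]{Cha26}.

\begin{lemma}\label{lem:shift}
Let $U'\subseteq U$, and let $\rho\in\K(U)$ be a positive contraction which is the identity on $U'$. Let $j:U\oplus R\to F\oplus U'$ be an isometric module map. Then
\[
\sigma=j\rho^{1/2}+(1-\rho)^{1/2}:U\to F\oplus U
\]
is an adjointable isometry. It differs from the inclusion by a compact operator, and $jR\subseteq\cok\sigma$.
\end{lemma}

\begin{proof}
The operator $j\rho^{1/2}$ is compact, and the range of $(1-\rho)^{1/2}$ is orthogonal to $F\oplus U'$. All the claims follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

We prove the theorem with $n$ replaced by $d=\edim A$. Put $B=C_0(\mathbb R^j)\otimes A$, so that $\pi_j(U(A))=\pi_0(U(B))$ and $K_{j+1}(A)=K_1(B)$. Let $H=\ell^2(B)$. The module $B$ has rank at least $k$ everywhere.

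Suppose that $j+d\leq2k$. A class in $K_1(B)$ is represented by a unitary $z\in U(\K(B\oplus H))$. The isometry $z|_H$ has cokernel isomorphic to $B$. By Lemma~\ref{lem:product} and Theorem~\ref{thm:cancel}, $z\oplus1$ is homotopic to a unitary which is the identity on the complement of $B$. This proves surjectivity.

Suppose that $j+d+1\leq2k$, and let $v\in U(B)$ have trivial class. Choose a path $z_\tau$ in $U(\K(B\oplus H))$ from $v\oplus1$ to $1$. The isometries $z_\tau|_H$ equal the inclusion at both endpoints. So they define an isometry to which Theorem~\ref{thm:cancel} applies over $C_0((0,1))\otimes B$. We obtain a loop of unitaries $u_\tau$, based at $1$, such that $u_\tau(z_\tau\oplus1)=v_\tau\oplus1$ with $v_\tau\in U(B)$. The path $v_\tau$ joins $v$ to $1$. \qed

\section{Operators of positive defect}\label{sec:defect}

Cuntz comparison asks for an operator which is bounded below on a prescribed compactly contained submodule. The operator $\beta$ will be used to prescribe that submodule. In this section we show that a tracial index condition suffices to construct such an operator.

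\subsection{Cokernels}

Fix $\beta\in\LL(E)_+$ and put $E_\beta=\ol{\beta E}$. If $t\in\LL(E,F)$ is $\beta$-injective, then $(t,\beta^{1/2}):E\to F\oplus E_\beta$ is left invertible. We denote its cokernel by $\cok_\beta t$. Up to isomorphism, it is constant along paths of $\beta$-injective operators.

\begin{lemma}\label{lem:cok}
\begin{enumerate}
\item If $t$ is $\beta$-injective, then $\cok_\beta t$ is isomorphic to a closed submodule $C\subseteq F$ with $t^*C\subseteq E_\beta$. If $t^*t+\beta=1$, we can take $C=\ol{(1-tt^*)F}$.
\item Suppose that $t-t'$ is compact and that $t^*t+\beta$ is invertible modulo $\K(E)$. There is a compactly supported module $G_2$ with the following property. If $r:E\to G$ and $r':E\to G'$ are compact and $(t,r)$ and $(t',r')$ are $\beta$-injective, then
\[
\cok_\beta(t,r)\oplus G'\oplus G_2\cong\cok_\beta(t',r')\oplus G\oplus G_2 .
\]
\end{enumerate}
\end{lemma}

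\begin{proof}
(1) Let $Q$ be the projection onto $\cok_\beta t$. For $\xi\in E$, we have $Q(0,\beta^{1/2}\xi)=-Q(t\xi,0)$. So $QF$ is dense in $\cok_\beta t$. The coordinate projection $\cok_\beta t\to F$ thus has an adjoint with dense range, and its polar part is a unitary onto the closure $C$ of its range. Every $(\xi,\eta)\in\cok_\beta t$ satisfies $t^*\xi=-\beta^{1/2}\eta$, so $t^*C\subseteq E_\beta$. If $t^*t+\beta=1$, the compression of $Q$ to $F$ is $1-tt^*$.

(2) Let $t_\tau$ be the segment from $t$ to $t'$. Using an approximate unit, choose $e\in\K(E)_+$ such that $t_\tau^*t_\tau+\beta+e$ is invertible for all $\tau$. After a small cut-down of $e$, the module $G_2=\ol{eE}$ is compactly supported. Put $r_2=e^{1/2}$. The segments joining
\[
(t,r,0,0),\quad(t,r,0,r_2),\quad(t',0,r',r_2),\quad(t',0,r',0)
\]
consist of $\beta$-injective operators into $F\oplus G\oplus G'\oplus G_2$. Compare the cokernels at the two ends.
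\end{proof}

\begin{definition}
An operator $t\in\LL(E,F)$ has \textbf{positive defect} relative to $\beta$ if there are a compactly supported module $G_0$, a compact $r_0:E\to G_0$, a full class $c\in\Cu(A)$ and an integer $p\geq1$ such that $(t,r_0)$ is $\beta$-injective and
\begin{equation}\label{eq:defect}
\wh c+p\,\wh{[G_0]}\leq p\,\wh{[\cok_\beta(t,r_0)]}.
\end{equation}
\end{definition}

The formal difference $[\cok_\beta(t,r_0)]-[G_0]$ is an index of $t$, and \eqref{eq:defect} says that traces see this index as uniformly positive.

\subsection{The perturbation theorem}

\begin{theorem}\label{thm:perturb}
Let $A$ have finite nuclear dimension and $\edim A\leq2$, and let $F$ be full. If $t\in\LL(E,F)$ has positive defect relative to $\beta$, then $t$ has a $\beta$-injective compact perturbation $t'$. If $\beta=0$ and $\Prim A$ is compact, then $t'$ can be chosen with full cokernel.
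\end{theorem}

\begin{proof}
Let $n$ be the nuclear dimension, let $M=M(n)$, and let $G_0,r_0,c,p$ be as in \eqref{eq:defect}. Put $K=2(n+1)p(2M+3)$, and let $I$ be the ideal on which $c$ has rank at least $K$.

\textbf{Step 1: solving the problem over $A/I$.} Let $\pi$ be an irreducible representation of $A/I$. Since $c$ is full and of finite rank at $\pi$, we have $\pi(A)=\K(H_\pi)$. So compactly supported modules have finite rank at $\pi$, and \eqref{eq:defect} gives
\begin{equation}\label{eq:rank}
\rk_\pi\cok_\beta(t,r_0)\geq\rk_\pi G_0+1 .
\end{equation}
By Lemma~\ref{lem:cok}(1), the left side is at most the codimension of $(t,r_0)_\pi(\ker\beta_\pi)$ in $(F\oplus G_0)_\pi$. That codimension is $\gamma_\pi(t)+\rk_\pi G_0$, so $\gamma_\pi(t)\geq1$.

By Lemma~\ref{lem:low} and \eqref{eq:glue}, $t$ has a compact perturbation $t_1$ which is $\beta$-injective modulo $\K(EI)$. There are then a module $G$, compactly supported over $I$, and a compact $r:E\to G$ such that $(t_1,r)$ is $\beta$-injective. Put $z_0=[\cok_\beta(t_1,r)]$.

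\textbf{Step 2: finding room in the cokernel.} Let $G_2$ be given by Lemma~\ref{lem:cok}(2) for $t$ and $t_1$. By that lemma and \eqref{eq:rank}, $z_0$ is non-zero in every irreducible representation of $A/I$. So $z_0$ and $I$ together generate $A$. Choose $G_3$, compactly supported over $I$, such that $[G_0]+[G_2]$ is dominated by a finite multiple of $z_0+[G_3]$. If $\Prim A$ is compact, arrange also that $z_0+[G_3]$ is full. Choose $G^+$, compactly supported over $I$, with $G\oplus G_3\Subset G^+$.

Write $c=[X]$ and apply (C5) to $\K(XI)$. This gives a class $f=[b]\in\Cu(I)$ with $Kf\leq2(n+1)c$, together with $N\geq2$ and $\delta>0$ such that $[G^+]\leq N[(b-\delta)_+]$. In particular,
\begin{equation}\label{eq:small}
p(2M+3)\wh f\leq\wh c .
\end{equation}
For $0\leq i\leq N+1$, let $B_i$ be the Hilbert module generated by $(b-\frac{i\delta}{N+1})_+$. Then $B_{i+1}\Subset B_i$. Put
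\[
U=B_1\oplus\dots\oplus B_N\qquad\text{and}\qquad U'=B_2\oplus\dots\oplus B_{N+1}\Subset U .
\]
The point of this choice is that $U'$ is large, while $U$ exceeds it by no more than $f$.

By (C1), we may regard $G\oplus G_3$ as a submodule of $U'$. Let $T=(t_1,r):E\to F\oplus U'$ and $z=[\cok_\beta T]$. Then $z\geq z_0+[G_3]$, and Lemma~\ref{lem:cok}(2) gives
\[
z+[G_0]+[G_2]=[\cok_\beta(t,r_0)]+[U']+[G_2].
\]
A functional which is finite on $z$ is finite on $[G_0]$ and $[G_2]$. So \eqref{eq:defect} and \eqref{eq:small} yield $\wh{[U']}+(2M+3)\wh f\leq\wh z$. By Corollary~\ref{cor:gap}, $[U']+3f\leq z$.

The module $U\oplus B_1$ is compactly contained in $B_0\oplus\dots\oplus B_{N-1}\oplus B_0$, whose class is at most $[U']+3f$. By (C1) and Lemma~\ref{lem:cok}(1), there is an isometric module map
\[
j:U\oplus B_1\to F\oplus U'\qquad\text{with}\qquad T^*j(U\oplus B_1)\subseteq E_\beta .
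\]

\textbf{Step 3: cancelling $U$.} Let $\sigma=j\rho^{1/2}+(1-\rho)^{1/2}$ be given by Lemma~\ref{lem:shift}. Let $J$ be the ideal generated by $B_1$, so that $U$ is a Hilbert $J$-module. Both $F$ and $\cok\sigma\supseteq jB_1$ are non-zero in every irreducible representation of $J$. Theorem~\ref{thm:cancel}, with $d=2$, gives a unitary $v:\cok\sigma\to F$ which agrees with the coordinate projection modulo operators compact over $J$. Regard $T$ as a map into $F\oplus U$, and put
\[
t'=v(1-\sigma\sigma^*)T .
\]
Then $t'-t_1$ is compact over $J$, and $t'^*t'=T^*T-T^*\sigma\sigma^*T$.

As $T$ has range in $F\oplus U'$, we have $T^*\sigma=T^*j\rho^{1/2}$. This is a limit of finite rank operators with range in $E_\beta$, so $T^*\sigma\sigma^*T\in\ol{\beta\K(E)\beta}$. A state on $\LL(E)$ vanishing on $t'^*t'+\beta$ would therefore vanish on the invertible element $T^*T+\beta$. Hence $t'$ is $\beta$-injective.

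Finally, suppose that $\beta=0$ and $\Prim A$ is compact. The cokernel of $t'$ contains $vjB_1$, so it is non-zero in every irreducible representation of $J$. Over $A/J$ it agrees with the cokernel of $T$, which is full.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

Throughout this section, $A$ has finite nuclear dimension and $\edim A\leq2$. The same is then true of $A\otimes\Z$. We use that the ideals of $A\otimes\Z$ are those of the form $I\otimes\Z$, and that $I\to I\otimes\Z$ induces isomorphisms on $K$-theory and on traces.

\subsection{Proof of Theorem \ref{thm:B}}

A projection generates an ideal $I$ with compact primitive ideal space, and its class lies in $K_0(I)^{++}$. The map is clearly additive.

For injectivity, let $E$ and $F$ be the modules of two projections which generate the same ideal $I$ and have the same class in $K_0(I)$. Since $I$ is Morita equivalent to the unital algebra $\K(E)$, there is a unitary $E\oplus G\to F\oplus G$ with $G=E^m$ for some $m$. All adjointable operators on these modules are compact. Theorem~\ref{thm:cancel}, applied to the restriction of this unitary to $G$, gives $E\cong F$.

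For surjectivity, let $\Prim I$ be compact and let $\xi\in K_0(I)^{++}$. Put $H=\ell^2(I)$. Choose a contraction $t\in\LL(H)$ which is unitary modulo $\K(H)$ and whose index, taken as cokernel minus kernel, is $\xi$. By functional calculus, we may assume that $1-t^*t$ and $1-tt^*$ are cut-downs of positive compact operators. For every densely defined lower semicontinuous trace $\tau$, the pairing is then
\[
\tau_*(\xi)=\tau(1-tt^*)-\tau(1-t^*t)=d_\tau(1-tt^*)-d_\tau(1-t^*t).
\]
The second equality holds because $\tau(g(1-tt^*))=\tau(g(1-t^*t))$ for every non-negative continuous $g$ with $g(0)=g(1)=0$.

Choose a positive $a$ in the Pedersen ideal of $I$ and $\epsilon>0$ such that $c=[(a-\epsilon)_+]$ is full. The traces with $\tau(a)=1$ form a compact base, possibly empty, of the cone of densely defined traces. On this base, $\tau_*(\xi)$ is continuous and strictly positive, while $d_\tau(c)\leq1/\epsilon$. So there is $p$ with $d_\tau(c)\leq p\,\tau_*(\xi)$ on the whole cone.

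Let $G'$ be a full, compactly supported module. Put $G_0=\ol{(1-t^*t)H}\oplus G'$ and $r_0=((1-t^*t)^{1/2},0)$. By Lemma~\ref{lem:cok}(1), the isometry $(t,r_0)$ has cokernel isomorphic to $\ol{(1-tt^*)H}\oplus G'$. Every functional which is finite on this full module comes from a densely defined trace. Hence \eqref{eq:defect} holds with $\beta=0$. By Theorem~\ref{thm:perturb}, $t$ has a left invertible compact perturbation with full cokernel. The projection onto this cokernel is compact, full and of class $\xi$.

The last assertion of the theorem follows by applying the first to both $A$ and $A\otimes\Z$. \qed

\subsection{A criterion for Cuntz comparison}

\begin{proposition}\label{prop:criterion}
Let $E$ and $F$ be Hilbert $A$-modules. Then $[E]\leq[F]$ if and only if, for every $E'\Subset E$, there are a positive contraction $e\in\K(E)$ which is the identity on $E'$, an ideal $I$ and $t\in\K(E,F)$ such that:
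\begin{enumerate}
\item over $A/I$, the operator $e$ is a projection, $t^*t=e$ and $tt^*=1$;
\item $FI$ is full over $I$, and $t:EI\to FI$ has positive defect relative to $1-e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $[E]\leq[F]$. Let $b\in\K(E)$ be a positive contraction which is the identity on $E'$, and put $e=2(b-\frac12)_+$. By (C1), $e=t^*t$ for some $t\in\K(E,F)$. Let $I$ be the ideal generated by $C=\ol{(1-tt^*)F}$. Then (1) holds. By Lemma~\ref{lem:cok}(1), condition (2) holds with $G_0=0$, $p=1$ and $c=[C]$.

Conversely, suppose that (1) and (2) hold, and put $\beta=1-e$. Theorem~\ref{thm:perturb} gives $t'\in t+\K(EI,FI)$ which is $\beta$-injective on $EI$. By (1), $t'^*t'+\beta\in1+\K(EI)$. So $t'$ is $\beta$-injective on $E$, by \eqref{eq:glue}. Since $\beta$ vanishes on $E'$, the operator $t'$ is bounded below there. Hence $[E']\leq[F]$, and we take the supremum over $E'$.
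\end{proof}

By Theorem~\ref{thm:B}, an operator $t$ as in (1) exists precisely when, over $A/I$, the operators $e$ and $1_F$ are compact projections which generate the same ideal and have the same class in its $K_0$-group. Condition (2) is tracial.

\subsection{Proof of Theorem \ref{thm:A}}

Suppose that $[E\otimes\Z]\leq[F\otimes\Z]$, and let $E'\Subset E$. Choose $e$ as in the previous proof, and put $\beta=1-e$. By (C1), there is $s\in\K(E,F)\otimes\Z$ with $s^*s=e\otimes1$. Let $I\otimes\Z$ be the ideal generated by
\[
\cok_{\beta\otimes1}s\cong\ol{(1-ss^*)(F\otimes\Z)} .
\]
In particular, $FI$ is full over $I$. We verify the conditions of Proposition~\ref{prop:criterion} for this ideal. Bars denote images over $A/I$.

\textbf{The quotient.} We have $\bar s\bar s^*=1$. So $B=\K(\bar F)$ is unital, $\bar e$ is a projection, and $\bar s$ is a unitary from $\bar e\bar E\otimes\Z$ to $\bar F\otimes\Z$. By Theorem~\ref{thm:B}, there is a unitary $\bar t:\bar e\bar E\to\bar F$.

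The version of Theorem~\ref{thm:C} proved in Section~\ref{sec:cancellation}, with $k=1$ and $d=2$, shows that $U(B)\to K_1(B)\cong K_1(B\otimes\Z)$ is surjective. So we can choose $\bar t$ such that $\bar s(\bar t\otimes1)^*$ has trivial class in $K_1(B\otimes\Z)$. By the same theorem for $B\otimes\Z$, where $d=0$, this unitary lies in the identity component. It therefore lifts to $U(\K(F)\otimes\Z)$. Multiplying $s$ by the inverse of a lift, we may assume that $\bar s=\bar t\otimes1$.

Extend $\bar t$ by zero to $\bar E$, and lift it to $t\in\K(E,F)$. Then condition (1) holds, and $s-t\otimes1\in\K(EI,FI)\otimes\Z$.

\textbf{The ideal.} Restrict all operators to $EI$ and $FI$. Embed $\Z$ unitally in the universal UHF algebra, and approximate $s-t\otimes1$ by an element of $\K(EI,FI)\otimes M_p$. We obtain a compact perturbation $s_p$ of $t^{\oplus p}$ which is $\beta^{\oplus p}$-injective. The cokernels of $s_p$ and $s$ become isomorphic over the tensor product of $I$ with the UHF algebra. So the class $c$ of the cokernel of $s_p$ is full in $\Cu(I)$.

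As in the proof of Lemma~\ref{lem:cok}(2), choose a compactly supported $G_0$ and a compact $r_0:EI\to G_0$ such that $(s',r_0^{\oplus p})$ is $\beta^{\oplus p}$-injective for every $s'$ on the segment from $t^{\oplus p}$ to $s_p$. Then $(t,r_0)^{\oplus p}$ is homotopic to $(s_p,0)$ through $\beta^{\oplus p}$-injective operators. Hence
\[
p\,[\cok_\beta(t,r_0)]=c+p\,[G_0],
\]
which gives condition (2). Thus $[E]\leq[F]$. Example~\ref{ex:sharp} proves the last assertion of the theorem. \qed

\begin{example}\label{ex:sharp}
The algebra $\mathcal T_2$ is an essential unital extension of $C(S^3)$ by the compact operators, so its nuclear dimension is three \cite{GT22}. Its index map is an isomorphism. Hence a rank one projection $e$ has class zero in $K_0(\mathcal T_2)$. The projections $1\oplus e$ and $1$ are full and have the same class. By the results of this section applied to $\mathcal T_2\otimes\Z$, they are equivalent over that algebra.

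If $1\oplus e\precsim1$ held over $\mathcal T_2$, then $\mathcal T_2$ would contain a non-unitary isometry. Its symbol would be a map $S^3\to\mathbb T$ of non-zero index. This is impossible, since every such map is null-homotopic.
\end{example}

\section{Consequences}\label{sec:consequences}

\begin{proof}[Proof of Corollary \ref{cor:D}]
(1) The semigroup $\Cu(A\otimes\Z)$ is almost unperforated \cite{Ror04}. By Theorem~\ref{thm:A}, so is $\Cu(A)$.

(2) Represent $x,y,z$ by modules $X,Y,Z$. Since $x+z\ll y+z$, there are $U'\Subset U\Subset Z$ with $x+z\leq y+[U']$. Let $X'\Subset X$ be any submodule large enough that $[U]\leq\infty[X']$. By (C1), there is an isometric module map $j:U\oplus X'\to Y\oplus U'$. Lemma~\ref{lem:shift} gives an isometry $\sigma:U\to Y\oplus U$ whose cokernel contains $jX'$. Both $\cok\sigma$ and $Y$ are non-zero in every irreducible representation of the ideal generated by $U$. Theorem~\ref{thm:cancel} gives $\cok\sigma\cong Y$. So $[X']\leq y$, and taking the supremum over $X'$ gives $x\leq y$.

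(3) Take $k=1$ and $j=0$ in Theorem~\ref{thm:C}.

(4) Theorem~\ref{thm:C} applies for every $k$. A unital properly infinite C*-algebra has no non-zero finite-dimensional representation.
\end{proof}

\end{document}
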